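\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\it #2}\par\smallskip}

\begin{document}

\title[Long-range order for dense self-avoiding walks]{Long-range order in the dense phase\\ of self-avoiding walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a single self-avoiding walk in a large box of $\Z^d$ at supercritical fugacity. For the spread-out model in $d\ge3$, we prove that the two-point function has the same order of magnitude for all pairs of distinct sites, uniformly in the size of the box. This holds at every fugacity that exceeds the critical one by a given factor, once the range of the steps is large enough. It is the long-range order predicted by the interpretation of the walk as an $O(n)$ model with $n=0$.

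It follows that (1) the law of the endpoint is within a constant factor of the uniform law, and (2) the number of Hamiltonian paths between two sites is, up to a constant factor, independent of the sites. We also treat the nearest-neighbour weakly self-avoiding walk in continuous time. At high density we bound its two-point function by that of the XY model, which gives long-range order for $d\ge3$ and power-law bounds for $d=2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda=\{1,\dots,N\}^d$, let $|\cdot|$ be the supremum norm, and call two distinct sites $u,v$ \emph{adjacent} if $|u-v|\le R$. A \emph{self-avoiding walk} of length $|\omega|=j$ is a sequence $\omega=(\omega_0,\dots,\omega_j)$ of distinct sites of $\Lambda$ in which consecutive sites are adjacent. This is the spread-out model of range $R\in\mathbb N$, and we put $\Omega=(2R+1)^d$. We are concerned with the \emph{two-point function} at fugacity $z>0$,
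\begin{equation}
G(u,v)=\sum_{\omega\colon u\to v}z^{|\omega|},\qquad u,v\in\Lambda .
\end{equation}

Let $z_c$ be the reciprocal of the connective constant of the model on $\Z^d$, so that $z_c\ge1/\Omega$. For $z<z_c$, the two-point function decays exponentially in $|u-v|$, uniformly in $N$; see \cite{MS93}. The regime $z>z_c$ is the \emph{dense phase}, in which the walk fills the box \cite{Mad95,DKY14}. According to de Gennes \cite{Gen72,Gen79}, $G$ is the spin correlation of the $O(n)$ model at $n=0$, and the dense phase is the low-temperature phase of that model. One therefore expects \emph{long-range order} when $d\ge3$. Since $G$ grows exponentially with the volume in this phase, the prediction concerns ratios: there should be a constant $C$, independent of $N$, such that
\begin{equation}\label{LRO}
G(u,v)\le C\,G(u',v')\qquad\text{for all sites $u\ne v$ and $u'\ne v'$ of $\Lambda$.}
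\end{equation}
In other words, the two ends of the polymer should not be bound to each other. This does not follow from the space-filling property, because a walk can fill the box and still end next to its starting point. For spin and loop models with a positive integer $n$, long-range order is usually proved by reflection positivity, which is not available at $n=0$. To our knowledge, no form of \eqref{LRO} has been proved for a strictly or weakly self-avoiding walk on a Euclidean lattice.

Here we prove \eqref{LRO} in all dimensions $d\ge3$ for $z\ge\lambda/\Omega$, where $\lambda>1$ is arbitrary and $R$ is large depending on $d$ and $\lambda$. This covers all $z\ge\lambda z_c$. We also obtain
\begin{enumerate}
\item upper and lower bounds of order $N^{-d}$ for the law of the endpoint,
\item the analogue of \eqref{LRO} for Hamiltonian paths, and the order of magnitude of the ratio between the numbers of Hamiltonian paths and cycles,
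\item long-range order for $d\ge3$, and power-law bounds for $d=2$, for the nearest-neighbour weakly self-avoiding walk in continuous time at high density.
\end{enumerate}
We do not treat the strictly self-avoiding walk with nearest-neighbour steps, nor the limit $z\downarrow z_c$ at fixed $R$.

The difficulty is that the absence of closed loops is a non-local constraint. We cut the walk at its short steps and count the ways of reassembling the pieces. The count is a number of spanning trees times a product of Poisson weights, and once the tree is fixed the remaining weight is local. We then move the endpoint by adding a unit flow along a random path, and estimate the cost by the Cauchy--Schwarz inequality. The second moment counts pairs of disjoint walks that end close to each other. Such a pair can be joined into a single walk, and this closes the estimate.

Section~\ref{s:main} contains the main result, Theorem~\ref{t:main}, and its proof, apart from a Peierls estimate that is established in Section~\ref{s:peierls}. Section~\ref{s:weak} deals with the weakly self-avoiding walk and can be read independently. Earlier work and the origins of our tools are described in Section~\ref{s:disc}.

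\section{Long-range order for the spread-out walk}\label{s:main}

\begin{theorem}[Long-range order]\label{t:main}
Let $d\ge3$ and $\lambda>1$. There are constants $C,L_0,R_0$, depending only on $d$ and $\lambda$, such that \eqref{LRO} holds for all $R\ge R_0$, $N\ge L_0R$ and $z\ge\lambda/\Omega$.
\end{theorem}

No $\lambda<1$ has this property, since $z_c\ge1/\Omega$. As $C$ does not depend on $z$, the theorem extends to fully packed walks. Let $H(u,v)$ be the number of self-avoiding walks from $u$ to $v$ that visit every site of $\Lambda$.

\begin{cor}[Endpoints and Hamiltonian paths]\label{c:ham}
Under the assumptions of Theorem~\ref{t:main}, the following statements hold with a constant $C=C(d,\lambda)$.
\begin{enumerate}
\item[(i)] If a walk of positive length starting at $a$ is chosen with probability proportional to $z^{|\omega|}$, then it ends at any given $v\ne a$ with probability between $C^{-1}N^{-d}$ and $CN^{-d}$.
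\item[(ii)] $0<H(u,v)\le CH(u',v')$ for all $u\ne v$ and $u'\ne v'$.
\item[(iii)] The number of Hamiltonian paths divided by the number of Hamiltonian cycles lies between $C^{-1}N^{2d}/\Omega$ and $CN^{2d}/\Omega$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is immediate. For (ii), multiply \eqref{LRO} by $z^{1-N^d}$, let $z\to\infty$, and note that a box has at least one Hamiltonian path. For (iii), the sum of $H(u,v)$ over all ordered pairs is twice the number of unoriented paths, and the sum over adjacent ordered pairs is $2N^d$ times the number of unoriented cycles. These sums have of order $N^{2d}$ and $N^d\Omega$ terms.
\end{proof}

The proof of the theorem needs a Peierls estimate and two lemmas. In Sections~\ref{s:main} and~\ref{s:peierls}, ``walk'' means self-avoiding walk, and the \emph{weight} of a set $E$ of walks is $Z(E)=\sum_{\omega\in E}z^{|\omega|}$. Constants $C$ depend only on $d$ and $\lambda$, constants $C_d$ only on $d$, and both may change from line to line.

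\subsection{Cells}

Assume that $R\ge64$, and put $r=\lfloor R/8\rfloor$, $M=r^d$ and $L=\lfloor N/r\rfloor$. Cut $\{1,\dots,N\}$ into $L$ consecutive intervals, each with between $r$ and $2r$ elements. The products of these intervals are the \emph{cells}. We identify them with the points of $\B=\{1,\dots,L\}^d$, measure distances between cells in $\B$, and write $[u]$ for the cell of the site $u$. We write $x\sim y$ if $x,y$ are nearest neighbours in $\B$, and $x\simeq y$ if $x\sim y$ or $x=y$. A \emph{path} in $\B$ is a nearest-neighbour path. A set of cells is \emph{$j$-connected} if it is connected by jumps of length at most $j$.

Each cell has between $M$ and $2^dM$ sites, and $M\le\Omega\le C_dM$. Distinct sites $u,v$ with $|[u]-[v]|\le1$ are adjacent. Conversely, adjacent sites satisfy $|[u]-[v]|\le10$.

For a given walk, let $I_x$ be the number of steps with both ends in the cell $x$. For $y\sim x$, an \emph{$(x,y)$-return} is a string of four consecutive sites of the walk that lie in $x,y,y,x$, in this order. Let $I_{xy}$ be the number of these returns. Given $\delta>0$, we call $x$ \emph{good} if $I_x\ge\delta M$ and $I_{xy}\ge\delta M$ for all $y\sim x$, and \emph{bad} otherwise. Let $\P_{av}$ be the probability measure on walks from $a$ to $v$ that is proportional to $z^{|\omega|}$.

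\begin{prop}[Peierls estimate]\label{p:peierls}
There is $L_0=L_0(d,\lambda)$ with the following property. For every $\varepsilon>0$ there are $\delta>0$ and $R_0$, depending only on $d,\lambda,\varepsilon$, such that, for $R\ge R_0$, $N\ge L_0R$, $z\ge\lambda/\Omega$ and all sites $a\ne v$,
\[
\P_{av}(\text{all cells of $A$ are bad})\le\varepsilon^{|A|},\qquad A\subseteq\B .
\]
\end{prop}

\subsection{Counting walks with a given skeleton}

We use the BEST theorem \cite{AB51}. It concerns a finite directed multigraph in which every vertex $v$ has in-degree and out-degree both equal to some $d_v\ge1$. The number $t$ of spanning trees directed towards a given root does not depend on the root, and the number of Euler circuits beginning with a given arc is $t\prod_v(d_v-1)!$.

Fix a starting site $a$. For a cell $b$, let $\cW_b$ be the set of walks of positive length that start at $a$ and end in $b$, and put $Z_b=Z(\cW_b)$. A step from $u$ to $v$ is \emph{short} if $[u]\simeq[v]$. A \emph{skeleton} $\Sigma$ is an unordered collection of disjoint oriented walks without short steps, called \emph{pieces}, one of which, the first piece, starts at $a$. Pieces may be single sites, and we require that the total number $|\Sigma|$ of sites be at least two. A \emph{table} is a family $n=(n_{xy})_{x\simeq y}$ of non-negative integers indexed by ordered pairs of cells. We write
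\[
n!=\prod_{x\simeq y}n_{xy}!,\qquad h_x(n)=\min\{n_{xy},n_{yx}\colon y\simeq x\}.
\]
A walk determines a skeleton, obtained by deleting its short steps, and a table, in which $n_{xy}$ counts the steps from $x$ to $y$.

For a skeleton $\Sigma$, let $p_x$ be the number of pieces that end in $x$, and $q_x$ the number of pieces other than the first that start in $x$. Put
\[
\kappa(\Sigma)=z^{|\Sigma|-1}\prod_{x\colon p_x>0}(p_x-1)!\prod_{x\colon q_x>0}(q_x-1)! .
\]
For $\mu\colon\B\to\Z$, let $\cN(\mu)=\cN_\Sigma(\mu)$ be the set of tables with
\[
\sum_yn_{xy}=p_x-\mu_x\quad\text{for all $x$},\qquad\sum_xn_{xy}=q_y\quad\text{for all $y$}.
\]
The table of a walk in $\cW_b$ with skeleton $\Sigma$ belongs to $\cN(\one_b)$, where $\one_b$ is the indicator of $b$. We only use functions $\mu$ supported in $\{x\colon p_x>0\}$.

To $n\in\cN(\mu)$ we associate a directed multigraph $D(n)$. It has a vertex $x^+$ whenever $p_x>0$ and a vertex $y^-$ whenever $q_y>0$. There are $n_{xy}$ arcs from $x^+$ to $y^-$. In addition, every piece other than the first gives an arc from $y^-$ to $x^+$, where $y$ and $x$ are the cells in which it starts and ends. Let $t_b(n)$ be the number of spanning trees of $D(n)$ directed towards $b^+$, and put
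\[
w_b(n)=t_b(n)/n! .
\]

\begin{lemma}\label{l:count}
Let $b\ne c$ be cells.
\begin{enumerate}
\item[(i)] If $p_b>0$ and $n\in\cN(\one_b)$, then the walks in $\cW_b$ with skeleton $\Sigma$ and table $n$ have total weight $\kappa(\Sigma)w_b(n)$.
\item[(ii)] If $p_b,p_c>0$ and $m\in\cN(\one_c)$, then $w_b(m)\le w_c(m)$.
\item[(iii)] For every $A\subseteq\B$,
\begin{multline*}
\sum_{\Sigma\colon p_b,p_c>0}p_c\,\kappa(\Sigma)\sum_{k\in\cN(2\one_b-\one_c)}w_b(k)\,\one\{h_x(k)<\delta M-1\text{ for all }x\in A\}\\
\le2^dM\sum_{y\simeq c}Z\big(\omega\in\cW_y\colon\text{all cells of $A$ are bad}\big).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $o$ be the cell in which the first piece ends.

(i) Add an arc from $b^+$ to $o^+$. Then both degrees of $x^+$ equal $p_x$, and both degrees of $y^-$ equal $q_y$. The new arc leaves $b^+$, so it does not change the number of trees directed towards $b^+$. An Euler circuit beginning with this arc lists the remaining pieces in some order. Their concatenation after the first piece is a walk, because distinct sites in cells $x\simeq y$ are adjacent. Every walk with skeleton $\Sigma$ and table $n$ arises from exactly $n!$ circuits, which differ by permutations of parallel arcs from $x^+$ to $y^-$. Now apply the BEST theorem.

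(ii) Add an arc from $c^+$ to $o^+$. The resulting graph is balanced and has $t_c(m)$ trees directed towards $c^+$, hence equally many directed towards $b^+$. The latter include the trees counted by $t_b(m)$.

(iii) Add two arcs to $D(k)$, one from $b^+$ to $o^+$ and one from $b^+$ to $c^+$. The graph becomes balanced, with the degrees as in (i) except that $c^+$ has degree $p_c+1$. Consider the Euler circuits that begin with the first new arc, modulo permutations of parallel arcs as in (i), and give each the weight $z^{|\Sigma|-1}$. Their total weight is $p_c\kappa(\Sigma)w_b(k)$.

The second new arc splits such a circuit into two disjoint walks. The first, $\omega'$, starts at $a$ and ends in $b$. The second, $\omega''$, starts in a cell $y\simeq c$ and also ends in $b$. The table $k$ counts the short steps of $\omega'$ and $\omega''$, with one further unit in the entry $(c,y)$. Let $\omega\in\cW_y$ consist of $\omega'$, a step inside $b$, and the reversal of $\omega''$. From $\omega$ and the joining step we recover $\omega',\omega''$, and therefore $\Sigma$, $k$ and the circuit. Thus each $\omega$ arises at most $2^dM$ times.

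An $(x,x')$-return of $\omega$ that does not contain the joining step lies in $\omega'$ or in the reversal of $\omega''$. In either case it contributes one step to $k_{xx'}$ and one to $k_{x'x}$, and different $(x,x')$-returns have no step in common. Hence $k_{xx'},k_{x'x}\ge I_{xx'}-1$, and also $k_{xx}\ge I_x-1$. A cell with $h_x(k)<\delta M-1$ is therefore bad for $\omega$.
\end{proof}

\subsection{Random paths}

The next lemma is a variant of the exponential intersection tails of \cite{BPP98}. It is the only place where $d\ge3$ is needed. For $\Gamma,\Gamma'\subseteq\B$, put
\[
X(\Gamma,\Gamma')=\sum_{x\in\Gamma}\sum_{y\in\Gamma'}\e^{-|x-y|}.
\]

\begin{lemma}\label{l:paths}
For $d\ge3$ there is $\eta=\eta(d)>0$ such that, for all $L$ and all $b\ne c$ in $\B$, there is a random set $\Gamma\subseteq\B$, the range of a path from $b$ to $c$, for which two independent copies satisfy $\E\,\e^{\eta X(\Gamma,\Gamma')}\le2$.
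\end{lemma}

\begin{proof}
We may assume that $T:=|c-b|=|c_1-b_1|$. For integers $j\ge0$ and $i$ with $[(i-1)2^j,(i+1)2^j]\subseteq[0,T]$, let $\varphi_{ji}(t)=(1-|2^{-j}t-i|)_+$, and let $\zeta_{ji}$ be independent and uniform on $\{0\}\times[0,1]^{d-1}$. Let $F\colon\R^d\to[1,L]^d$ fold each coordinate into $[1,L]$ by repeated reflection. Define
\[
Y_t=F\Big(b+\frac tT(c-b)+\sum_{j,i}2^{3j/4}\varphi_{ji}(t)\zeta_{ji}\Big),\qquad t=0,\dots,T .
\]
Then $Y_0=b$ and $Y_T=c$, and the first coordinate moves monotonically at unit speed. On each unit interval at most two functions $\varphi_{ji}$ of each scale $j$ vary, so $|Y_t-Y_s|\le C_d|t-s|$. We obtain $\Gamma$ by rounding the $Y_t$ to points of $\B$ and joining consecutive points by shortest paths.

For an independent copy $Y'$, we have $|t-t'|\le|Y_t-Y'_{t'}|$, and hence $|Y_t-Y'_t|\le C_d|Y_t-Y'_{t'}|$. So, for some $\vartheta=\vartheta(d)>0$, we have $|Y_t-Y'_{t'}|\ge\frac12|t-t'|+\vartheta|Y_t-Y'_t|$. Consequently,
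\[
X(\Gamma,\Gamma')\le C_d\sum_{t,t'}\e^{-|Y_t-Y'_{t'}|}\le C_d\sum_{t=0}^TV_t,\qquad\text{where }V_t=\e^{-\vartheta|Y_t-Y'_t|}.
\]

Let $\mathcal F_s$ be generated by the $\zeta_{ji},\zeta'_{ji}$ with $(i-1)2^j<s$. Then $V_s$ is $\mathcal F_s$-measurable. Let $t\ge s$, and suppose that $u=\min(t-s,T-t)\ge2$. Choose $j$ with $u/4<2^j\le u/2$, and let $i$ be an integer nearest to $2^{-j}t$. Then $\varphi_{ji}(t)\ge\frac12$ and $\varphi_{ji}$ is supported in $[s,T]$, so $\zeta_{ji}$ is independent of $\mathcal F_s$. Given all the other variables, the last $d-1$ coordinates of $Y_t$ are independent. Each is obtained by folding a uniform variable on an interval of length between $\frac122^{3j/4}$ and $L-1$, and so has density at most $4\cdot2^{-3j/4}$. It follows that
\[
\E[V_t\mid\mathcal F_s]\le C_d(1+u)^{-3(d-1)/4},
\]
and this is trivially true for $u<2$ as well. The exponent $3(d-1)/4$ exceeds one, so $\E[\sum_{t\ge s}V_t\mid\mathcal F_s]\le C_d$. Ordering the times and conditioning successively gives $\E(\sum_tV_t)^k\le k!\,C_d^k$ for all $k$, which implies the claim.
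\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

We take $\varepsilon>0$ small, depending only on $d$, and let $\delta$ be given by Proposition~\ref{p:peierls}. Put
\[
K=\lfloor\delta M\rfloor-2,\qquad\alpha=\Big(\frac K{K-1}\Big)^2 .
\]
We take $R$ so large that $K\ge\delta M/2\ge3$, $\log\alpha\le\eta/2$ and $4\alpha^{3^d}\le5$. Summing Proposition~\ref{p:peierls} over the endpoint gives
\begin{equation}\label{peierlscell}
Z(\omega\in\cW_y\colon\text{all cells of $A$ are bad})\le\varepsilon^{|A|}Z_y,\qquad y\in\B,\ A\subseteq\B .
\end{equation}
Fix $a$, let $b$ be a cell that \emph{maximizes} $Z_b$, and let $c\ne b$ be any other cell. Let $\Gamma,\Gamma'$ be as in Lemma~\ref{l:paths}; the symbol $\E$ refers to these sets. There are six steps, of which the first five show that $Z_b\le CZ_c$.

We begin by bending $\Gamma$ around the cells where a table is small. The \emph{clusters} of a set $S\subseteq\B$ are its maximal $2$-connected subsets. Let $S(\Gamma)$ be the union of the clusters that meet $\Gamma$, and put
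\[
\mathcal H(\Gamma,S)=\Gamma\cup\{x\in\B\colon\operatorname{dist}(x,S(\Gamma))\le1\}.
\]
Both sets increase with $S$, and $\mathcal H(\Gamma,S)\cap S=S(\Gamma)$. A cell $x$ is \emph{closed} for a table $n$ if $h_x(n)<K$. If $S$ is the set of closed cells, let $\gamma(\Gamma,n)$ be the first, in some fixed order, of the self-avoiding paths from $b$ to $c$ in $\mathcal H(\Gamma,S)\setminus S$. It is undefined if there is no such path. Note that $\gamma(\Gamma,n)$ depends on $n$ only through $S(\Gamma)$.

\step1{For every $\Gamma$, the walks in $\cW_b$ for whose table $\gamma(\Gamma,n)$ is defined have weight at least $Z_b/2$.}

\begin{proof}
Suppose that $b,c\notin S$ and that $\gamma(\Gamma,n)$ is undefined. Then the complement of $\mathcal H(\Gamma,S)\setminus S$ contains a minimal set $Q$ that meets every path from $b$ to $c$ in $\B$. A minimal separating set in a box is $1$-connected \cite{DP96,Tim13}. The set $Q$ meets $\Gamma$, necessarily in $S(\Gamma)$. Any cell of $Q$ within distance one of $S(\Gamma)$ lies in $\mathcal H(\Gamma,S)\cap S=S(\Gamma)$. Hence all cells of $Q$ are closed, and therefore bad.

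If $|Q|=j$, then $Q$ lies within distance $j$ of $b$ or of $c$. This is clear for $j\ge L$. For $j<L$, the complement in $\B$ of the smallest box containing $Q$ is connected, so this box contains $b$ or $c$. At most $C_d^j$ sets $Q$ of size $j$ are therefore possible. By \eqref{peierlscell}, the walks for which the path is undefined have weight at most $(2\varepsilon+\sum_{j\ge1}(C_d\varepsilon)^j)Z_b\le Z_b/2$.
\end{proof}

For a self-avoiding path $\gamma=(x_0,\dots,x_j)$ from $b$ to $c$, define
\[
\xi_\gamma=\sum_{i=1}^j\big(\one_{(x_{i-1},x_i)}-\one_{(x_i,x_i)}\big).
\]
The row sums of $\xi_\gamma$ are $\one_b-\one_c$ and its column sums vanish. Thus $n+\xi_{\gamma(\Gamma,n)}\in\cN(\one_c)$ whenever $n\in\cN(\one_b)$ and the path is defined. In that case $p_b,p_c\ge K$, and from now on all sums over $\Sigma$ are restricted to skeletons with this property.

A directed tree uses at most one arc from each family of parallel arcs. Hence $t_b(n)=\sum_\tau\theta_\tau\prod n_{xy}^{\tau_{xy}}$, where $\tau$ runs over the tables with entries in $\{0,1\}$, and the coefficients $\theta_\tau\ge0$ depend on $\Sigma$ and $b$ but not on $n$. This gives
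\begin{equation}\label{treeexp}
w_b(n)=\sum_\tau\theta_\tau f_\tau(n),\qquad\text{where }f_\tau(n)=\frac{\one\{n\ge\tau\}}{(n-\tau)!}.
\end{equation}
For given $\Sigma$ and $\tau$, and for $m\in\cN(\one_c)$, let
\[
\psi_\tau(m)=\E\sum_{n\in\cN(\one_b)}f_\tau(n)\,\one\{\gamma(\Gamma,n)\text{ is defined and }n+\xi_{\gamma(\Gamma,n)}=m\}.
\]
The shift lowers only entries that are at least $K$, so $\psi_\tau(m)>0$ implies $f_\tau(m)>0$. With the convention $0/0=0$, put
\[
\mathcal S=\sum_\Sigma\kappa(\Sigma)\sum_\tau\theta_\tau\sum_{m\in\cN(\one_c)}\frac{\psi_\tau(m)^2}{f_\tau(m)} .
\]

\step2{$Z_b^2\le4Z_c\,\mathcal S$.}

\begin{proof}
By \eqref{treeexp}, Lemma~\ref{l:count}(i) and Step 1, $\sum_{\Sigma,\tau,m}\kappa(\Sigma)\theta_\tau\psi_\tau(m)\ge Z_b/2$. By \eqref{treeexp} and Lemma~\ref{l:count}(i) and (ii), $\sum_{\Sigma,\tau,m}\kappa(\Sigma)\theta_\tau f_\tau(m)\le Z_c$. Now apply the Cauchy--Schwarz inequality.
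\end{proof}

Given $\Gamma,\Gamma'$ and a table $k$, call a pair of paths $(\gamma,\gamma')$ \emph{admissible} if $k+\xi_\gamma$ and $k+\xi_{\gamma'}$ are tables and
\[
\gamma=\gamma(\Gamma,k+\xi_{\gamma'}),\qquad\gamma'=\gamma(\Gamma',k+\xi_\gamma).
\]

\step3{We have}
\begin{equation}\label{second}
\mathcal S\le\E\sum_\Sigma\kappa(\Sigma)\sum_{k\in\cN(2\one_b-\one_c)}w_b(k)\sum_{(\gamma,\gamma')\text{ admissible}}\alpha^{|\gamma\cap\gamma'|}.
\end{equation}

\begin{proof}
Expanding the square in $\mathcal S$ gives terms $f_\tau(n)f_\tau(n')/f_\tau(m)$ with $n,n'\ge\tau$ and $m=n+\xi_\gamma=n'+\xi_{\gamma'}$, where $\gamma=\gamma(\Gamma,n)$ and $\gamma'=\gamma(\Gamma',n')$. Put $k=n+n'-m$. Then $n=k+\xi_{\gamma'}$ and $n'=k+\xi_\gamma$, so $(k,\gamma,\gamma')$ determines $(n,n')$.

Consider one entry $e$. If $\xi_\gamma$ or $\xi_{\gamma'}$ vanishes at $e$, then $(k_e,m_e)$ is a permutation of $(n_e,n'_e)$. Otherwise the two shifts agree at $e$, since both are $-1$ on the diagonal and $+1$ off it. In this case $n_e=n'_e\ge K$ and $\{k_e,m_e\}=\{n_e-1,n_e+1\}$. In both cases $k_e\ge\tau_e$, so $k$ is a table, and it lies in $\cN(2\one_b-\one_c)$. There are at most $2|\gamma\cap\gamma'|$ entries of the second kind. With $j=n_e-\tau_e\ge K-1$, each contributes the factor $(j+1)!(j-1)!/j!^2\le K/(K-1)$ to the ratio $f_\tau(n)f_\tau(n')/(f_\tau(m)f_\tau(k))$. Therefore
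\[
\frac{f_\tau(n)f_\tau(n')}{f_\tau(m)}\le\alpha^{|\gamma\cap\gamma'|}f_\tau(k).
\]
Admissibility does not involve $\tau$, so we may sum over $\tau$ using \eqref{treeexp}.
\end{proof}

Let $V=\{x\colon h_x(k)\le K\}$, and let $W$ be the union of those clusters of $V$ that are within distance one of both $\Gamma$ and $\Gamma'$.

\step4{The innermost sum in \eqref{second} is at most $\alpha^{|\Gamma\cap\Gamma'|}\,5^{|W|}$.}

\begin{proof}
Let $(\gamma,\gamma')$ be admissible, and let $S$ be the set of closed cells of $k+\xi_{\gamma'}$. A shift changes each entry by at most one, so $S\subseteq V$. Hence $\gamma\subseteq\mathcal H(\Gamma,V)$, and likewise $\gamma'\subseteq\mathcal H(\Gamma',V)$.

The path $\gamma$ is determined by $S(\Gamma)$, and therefore by $S\cap V(\Gamma)$. If $x\notin\gamma'$, then $h_x(k+\xi_{\gamma'})=h_x(k)$, so $k$ alone decides whether $x\in S$. If $x\in V(\Gamma)\cap\gamma'$, then $x\in V\cap\mathcal H(\Gamma',V)=V(\Gamma')$, and so $x\in W$. Thus at most $2^{|W|}$ paths $\gamma$ occur in admissible pairs. The same holds for $\gamma'$.

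Finally, a cell that is within distance one of two clusters forces these clusters to coincide. So every cell of $\mathcal H(\Gamma,V)\cap\mathcal H(\Gamma',V)$ lies in $\Gamma\cap\Gamma'$ or within distance one of $W$. This gives $|\gamma\cap\gamma'|\le|\Gamma\cap\Gamma'|+3^d|W|$, and the claim follows from $4\alpha^{3^d}\le5$.
\end{proof}

\step5{$\mathcal S\le CZ_b$, and consequently $Z_b\le CZ_c$.}

\begin{proof}
Since $p_c\ge K\ge\delta M/2$ and $K<\delta M-1$, Lemma~\ref{l:count}(iii), \eqref{peierlscell} and the maximality of $Z_b$ give
\begin{equation}\label{kpeierls}
\sum_\Sigma\kappa(\Sigma)\sum_kw_b(k)\one\{A\subseteq V\}\le C_d\delta^{-1}\varepsilon^{|A|}Z_b,\qquad A\subseteq\B .
\end{equation}
Fix $\Gamma,\Gamma'$, and let $\mathcal A$ be the family of $2$-connected sets within distance one of both. The set $W$ is a disjoint union of members of $\mathcal A$. Summing \eqref{kpeierls} over its possible values, we get
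\[
\sum_\Sigma\kappa(\Sigma)\sum_kw_b(k)5^{|W|}\le C_d\delta^{-1}Z_b\prod_{A\in\mathcal A}\big(1+(5\varepsilon)^{|A|}\big).
\]
At most $C_d^j$ sets of size $j$ are $2$-connected and within distance one of a given cell $x$. If such a set is also within distance one of $y$, then $|x-y|\le2j$. Hence, for $\varepsilon$ small,
\[
\sum_{A\in\mathcal A}(5\varepsilon)^{|A|}\le X(\Gamma,\Gamma')\sum_{j\ge1}(5\e^2C_d\varepsilon)^j\le\frac\eta2X(\Gamma,\Gamma').
\]
Also $\alpha^{|\Gamma\cap\Gamma'|}\le\e^{\eta X(\Gamma,\Gamma')/2}$. Steps 3 and 4 and Lemma~\ref{l:paths} now yield $\mathcal S\le C_d\delta^{-1}Z_b$. The second assertion follows from Step 2.
\end{proof}

It remains to pass from cells to sites.

\step6{For every site $v\ne a$, we have $C^{-1}Z_{[v]}\le MG(a,v)\le CZ_{[v]}$.}

\begin{proof}
Put $x=[v]$. The walks $\omega=(\omega_0,\dots,\omega_j)$ from $a$ to $v$ for which $x$ is good have weight at least $G(a,v)/2$. For each of the at least $\delta M$ steps $(\omega_i,\omega_{i+1})$ inside $x$, the walk $(\omega_0,\dots,\omega_i,\omega_j,\omega_{j-1},\dots,\omega_{i+1})$ lies in $\cW_x$. Since $v$ is known, this walk determines $\omega$ and $i$. Hence $\delta MG(a,v)\le2Z_x$.

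For the other bound, let $E$ be the set of walks in $\cW_x$ for which all cells within distance $11$ of $x$ are good. For $\varepsilon$ small, $Z(E)\ge Z_x/2$. The walks in $E$ that end at $v$ have weight at most $G(a,v)$. Those that avoid $v$ can be extended to $v$, so they have weight at most $G(a,v)/z\le CMG(a,v)$.

Let $E'$ consist of the remaining walks $(\omega_0,\dots,\omega_j)$ in $E$, for which $v=\omega_i$ with $0<i<j$. Let $y$ be the cell containing the integer part of $(\omega_{i-1}+\omega_j)/2$. Then $|y-x|\le10$. As $|\omega_{i-1}-\omega_j|\le5R/4$, every site of $y$ is within distance $R$ of both $\omega_{i-1}$ and $\omega_j$. Choose $y'\sim y$. Since $y'$ is good, at least $\delta M-2$ sites $u\notin\{\omega_{i-1},\omega_i\}$ are the second site of a $(y',y)$-return. Deleting such a site $u$ from $\omega$ leaves a walk. In this walk, reverse the part from $v$ to $\omega_j$, and insert $u$ between $\omega_{i-1}$ and $\omega_j$. The result is a walk of length $j$ from $a$ to $v$. To recover $\omega$ from it, it suffices to name $u$ and the predecessor of $u$ in $\omega$, for which there are at most $CM^2$ choices. Hence $(\delta M-2)Z(E')\le CM^2G(a,v)$. Adding the three contributions gives $Z_x\le CMG(a,v)$.
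\end{proof}

By Steps 5 and 6, $G(a,v)\le CG(a,v')$ for all $a$ and all $v,v'\ne a$. Given $u\ne v$ and $u'\ne v'$, choose $a\notin\{u,u'\}$. Since $G$ is symmetric,
\[
G(u,v)\le CG(u,a)\le C^2G(a,u')\le C^3G(u',v').
\]
This proves Theorem~\ref{t:main}. \qed

\section{Proof of the Peierls estimate}\label{s:peierls}

In this section we fix $a\ne v$, write $\P=\P_{av}$, and let $s_x$ be the number of sites of the cell $x$ visited by the walk. We always assume that $z\ge\lambda/\Omega$ and $N\ge L_0R$, and $R$ is taken large after all other parameters have been chosen. Section~\ref{s:moves} introduces the local moves, Section~\ref{s:density} shows that $s_x$ is of order $M$, and Section~\ref{s:returns} completes the proof.

\subsection{Local moves}\label{s:moves}

Suppose that we are given a family of moves $\omega\to\omega'$ from a set $E$ of walks into a set $E'$. Suppose that the sum of $z^{|\omega'|-|\omega|}$ over the moves from any $\omega\in E$ is at least $\mathsf B$, and that at most $\mathsf D$ moves lead to any given $\omega'$. Double counting gives
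\begin{equation}\label{mvm}
\P(E)\le(\mathsf D/\mathsf B)\,\P(E').
\end{equation}

A \emph{parallel pair} in the cell $x$ is a pair of times $0<i<j<|\omega|$ with $j\ge i+4$ such that
\[
[\omega_i]=[\omega_j]=x,\qquad[\omega_{i-1}]=[\omega_{j-1}],\qquad[\omega_{i+1}]=[\omega_{j+1}].
\]
The pair $([\omega_{i-1}],[\omega_{i+1}])$ takes at most $21^{2d}$ values. So there are at least $s_x^2/C_d$ parallel pairs in $x$ as soon as $s_x\ge C_d$. Each of them gives two new walks from $a$ to $v$:
\begin{align}
&(\omega_0,\dots,\omega_i,\ \omega_j,\omega_{j-1},\dots,\omega_{i+1},\ \omega_{j+1},\dots,v),\label{M1}\\
&(\omega_0,\dots,\omega_{i-1},\ \omega_{j-1},\omega_{j-2},\dots,\omega_{i+1},\ \omega_{j+1},\dots,v).\label{M2}
\end{align}
The first has the range of $\omega$ and contains the new step $(\omega_i,\omega_j)$ inside $x$. The second omits the sites $\omega_i$ and $\omega_j$.

We shall also use that every $A\subseteq\B$ contains at least $|A|/(2j+1)^d$ cells at mutual distances greater than $j$. To prove a bound $\varepsilon^{|A|}$ with arbitrary $\varepsilon>0$, it is therefore enough to treat such separated sets, provided that $j$ does not depend on $\varepsilon$.

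\subsection{Positive local density}\label{s:density}

Fix an integer $L_0\ge3$ such that $\vartheta=(1-2/L_0)^d$ satisfies $\vartheta\lambda>1$, and put $L_1=10L_0$. Given $\delta_1>0$, we call $x$ \emph{sparse} if $s_x<\delta_1M$.

\begin{lemma}\label{l:local}
For every $\varepsilon>0$ there is $\delta_1>0$ such that the following holds for large $R$. Let $x\in\B$, and let $E$ be a set of walks from $a$ to $v$, each of which leaves $x$ sparse and visits a cell within distance one of $x$. Let $E^x$ be the set of walks from $a$ to $v$ whose range is obtained from the range of a walk in $E$ by adding sites in cells within distance $L_1$ of $x$. Then $\P(E)\le\varepsilon\P(E^x)$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the cells within distance one of $x$. Choose a cube $Q\subseteq\Lambda$ of side $L_0R$ that contains all sites of $\Lambda$ within distance $R$ of $U$. Every cell meeting $Q$ is within distance $L_1$ of $x$.

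Consider the matrix $\mathsf A(u,u')=\one\{|u-u'|\le R\}$ on $Q$. It is symmetric, and $\langle1,\mathsf A1\rangle\ge\vartheta\Omega|Q|$. By the spectral theorem and Jensen's inequality, $\langle1,\mathsf A^i1\rangle\ge(\vartheta\Omega)^i|Q|$ for even $i$. With $j_0=2L_0$, we also have $\mathsf A^{j_0}(u,u')\ge\Omega^{j_0-1}/C$ for all $u,u'\in Q$, since the $t$-th intermediate site may be any site of $Q$ within distance $R/4$ of $u+t(u'-u)/j_0$. Combining these bounds, we get
\begin{equation}\label{rw}
\mathsf A^j(u,u')\ge\vartheta^j\Omega^{j-1}/C\qquad\text{for all $u,u'\in Q$ and even $j\ge2j_0$.}
\end{equation}

Let $E_0$ be the set of walks in $E$ with $s_y\le\sigma_0M$ for all cells $y$ that meet $Q$, where $\sigma_0\le\frac12$ is chosen below. For $\omega\in E_0$, let $(\omega_i,\omega_{i+1})$ be the first step with an end in $U$. Among the sequences counted by $\mathsf A^j(\omega_i,\omega_{i+1})$, at most $(Cj\sigma_0\Omega+j^2)\Omega^{j-2}$ have an intermediate site on $\omega$ or two equal intermediate sites. For given $j$, this is less than half of the right side of \eqref{rw} if $\sigma_0$ is small and $R$ is large. Replacing the step by any of the other sequences gives a walk in $E^x$ with $j-1$ more steps. So \eqref{mvm} applies with $\mathsf B=(\vartheta\lambda)^j/C$. The new walk first visits $U$ at a time in $[i,i+j]$, so we may take $\mathsf D=j+1$. Choosing first $j$ and then $\sigma_0$, we obtain $\P(E_0)\le\frac\varepsilon2\P(E^x)$.

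For the other walks, let $\chi\in(0,1)$, define $\sigma_{t+1}=\chi\sigma_t^2$, and put $\delta_1=\sigma_{dL_1}$. If $\omega\in E\setminus E_0$, follow a shortest path to $x$ from a cell that meets $Q$ and has more than $\sigma_0M$ visited sites. The path has at most $dL_1$ steps and ends in a sparse cell. Hence there are $t<dL_1$ and cells $y\sim y'$ within distance $L_1$ of $x$ such that
\begin{equation}\label{drop}
s_y\ge\sigma_tM\qquad\text{and}\qquad s_{y'}<\sigma_{t+1}M .
\end{equation}
There are at most $C$ triples $(t,y,y')$. Fix one, and consider the walks in $E$ that satisfy \eqref{drop}. Apply \eqref{M1} to a parallel pair $(i,j)$ in $y$, and insert an unvisited site of $y'$ between $\omega_i$ and $\omega_j$. There are at least $M/2$ such sites, and $zM\ge1/C$, so we may take $\mathsf B=\sigma_t^2M^2/C$. The move is recovered from its result by naming the inserted site and $\omega_{j+1}$, so we may take $\mathsf D=(\sigma_{t+1}M+1)CM$. Summing over the triples gives
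\[
\P(E\setminus E_0)\le C\big(\chi+\delta_1^{-2}M^{-1}\big)\P(E^x).
\]
This is at most $\frac\varepsilon2\P(E^x)$ if $\chi$ is small and $R$ is large.
\end{proof}

\begin{lemma}\label{l:sparse}
For every $\varepsilon>0$ there is $\delta_1>0$ such that, for large $R$ and all $A\subseteq\B$, the probability that all cells of $A$ are sparse is at most $\varepsilon^{|A|}$.
\end{lemma}

\begin{proof}
We may assume that $A$ is non-empty and that its cells are at mutual distances greater than $2L_1$. Let $y\in A$ be closest to $[a]$, and put $m=|y-[a]|$. Choose cells $y=x_0,\dots,x_m=[a]$ with $|x_i-x_{i+1}|=1$, so that $|x_i-x_j|=|i-j|$. For any other $y'\in A$, we have $|y'-x_i|\ge m-(m-i)=i$ and $|y'-x_i|>2L_1-i$. Hence $|y'-x_i|>L_1$ for all $i$.

Let $\iota(\omega)$ be the least $i$ such that $\omega$ visits $x_i$. Let $E_i$ be the event that all cells of $A$ are sparse and $\iota=i$. Lemma~\ref{l:local} applies to $E_i$ with $x=x_{\max(i-1,0)}$. On $E_i^x$, all cells of $A\setminus\{y\}$ are still sparse, and $i-1-L_1\le\iota\le i$. So a walk belongs to at most $L_1+2$ of these sets, and summing over $i$ gives
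\[
\P(\text{all cells of $A$ are sparse})\le(L_1+2)\,\varepsilon\,\P(\text{all cells of $A\setminus\{y\}$ are sparse}).
\]
The claim follows by induction, since $\varepsilon$ in Lemma~\ref{l:local} is arbitrary.
\end{proof}

\subsection{Internal steps and returns}\label{s:returns}

\begin{proof}[Proof of Proposition~\ref{p:peierls}]
Let $\varepsilon\in(0,1)$, and take $\delta_1$ from Lemma~\ref{l:sparse}. For $0<\delta\le\delta_2$ and $y\sim x$, consider the events
\[
F_x=\{s_x\ge\delta_1M,\ I_x<\delta_2M\},\qquad F_{xy}=\{I_x\ge\delta_2M,\ s_y\ge\delta_1M,\ I_{xy}<\delta M\}.
\]
They depend only on the range of the walk and on its unoriented steps in the cells within distance one of $x$.

On $F_x$, apply \eqref{M1} to a parallel pair in $x$. Here $\mathsf B=\delta_1^2M^2/C$. The new walk has at most $\delta_2M+2$ steps inside $x$, and the move is recovered by naming one of these steps and the site $\omega_{j+1}$. Thus $\mathsf D=(\delta_2M+2)CM$. We choose $\delta_2$ so that $\mathsf D/\mathsf B\le\varepsilon$ for large $R$.

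On $F_{xy}$, apply \eqref{M2} to a parallel pair in $y$. All steps inside $x$ survive. Insert the two omitted sites $\omega_i,\omega_j$, in this order, into one of these steps, which creates an $(x,y)$-return. Here $\mathsf B=\delta_1^2\delta_2M^3/C$. The result has at most five new steps, and hence at most $\delta M+15$ returns of type $(x,y)$. The move is recovered by naming one of these returns and the sites $\omega_{i-1}$ and $\omega_{j+1}$. Thus $\mathsf D=(\delta M+15)CM^2$. We choose $\delta$ so that $\mathsf D/\mathsf B\le\varepsilon$ for large $R$.

Both kinds of move preserve the range, and change unoriented steps only within distance $11$ of $x$. They therefore preserve $F_{x'}$ and $F_{x'y'}$ whenever $|x'-x|>12$. By \eqref{mvm} and induction, $\bigcap_{x\in A}F_x$ has probability at most $\varepsilon^{|A|}$ if the cells of $A$ are at mutual distances greater than $12$. The same holds for $\bigcap_{x\in A}F_{x,x+e}$, for each unit vector $e$ with $A+e\subseteq\B$. For general $A$ we get the bound $\varepsilon^{|A|/25^d}$.

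If $x$ is bad, then one of $4d+2$ alternatives holds: $x$ is sparse, or $F_x$ occurs, or for some unit vector $e$ the cell $x+e$ is sparse or $F_{x,x+e}$ occurs. If all cells of $A\ne\emptyset$ are bad, then at least $|A|/(4d+2)$ of them share an alternative. This has probability at most
\[
(4d+2)\,2^{|A|}\,\varepsilon^{|A|/(25^d(4d+2))}.
\]
Since $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{The weakly self-avoiding walk}\label{s:weak}

For a soft repulsion in continuous time, the second moment argument can be replaced by a correlation inequality. This allows nearest-neighbour steps and includes $d=2$. In this section $a,b,c,x,y$ are sites of $\Z^d$, and $x\sim y$ means that they are nearest neighbours.

Let $(X_t)_{t\ge0}$ be the walk on $\Z^d$ that jumps to each neighbour at rate one, and let $\ell_T(x)$ be the time it spends at $x$ before time $T$. For $g>0$, $\nu\in\R$ and a box $\Lambda$, the two-point function is
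\[
\mathcal G_\Lambda(a,b)=\int_0^\infty\E_a\Big[\e^{-g\sum_x\ell_T(x)^2}\,\one\{X_T=b,\ X_t\in\Lambda\text{ for all }t\le T\}\Big]\e^{-\nu T}\,\d T .
\]
It is finite for every $\nu$, since $\sum_x\ell_T(x)^2\ge T^2/|\Lambda|$. The density is high when $\nu$ is very negative.

The XY model with couplings $J_{xy}\ge0$ on a finite graph is the law of angles $\theta_x\in[0,2\pi)$ with density proportional to $\exp\sum_{\{x,y\}}J_{xy}\cos(\theta_x-\theta_y)$. Its expectation is $\langle\cdot\rangle_J$, and we write $\langle\cdot\rangle_{\Lambda,\beta}$ when all edges of $\Lambda$ have coupling $\beta$. Ginibre's inequality \cite{Gin70} states that the functions $\cos(\mu\cdot\theta)$, with integer vectors $\mu$, have non-negative means and covariances. In particular, their means increase with the couplings.

\begin{theorem}[Comparison with the XY model]\label{t:weak}
Let $d\ge2$, $g>0$ and $\beta\ge1$. There is $\nu_0\in\R$ such that for each $\nu\le\nu_0$ there is $C=C(d,g,\beta,\nu)$ with
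\[
\mathcal G_\Lambda(a,c)\ge C^{-1}\langle\cos(\theta_b-\theta_c)\rangle_{\Lambda,\beta}\;\mathcal G_\Lambda(a,b)
\]
for every box $\Lambda$ and all $a,b,c\in\Lambda$.
\end{theorem}

As $\Lambda\uparrow\Z^d$, the XY correlation increases to a limit. If $d\ge3$ and $\beta$ is large, this limit is bounded away from zero uniformly in $b,c$ \cite{FSS76}; see also \cite[Section~1.2]{DG23}. If $d=2$, $\varepsilon>0$ and $\beta$ is large depending on $\varepsilon$, it is at least a constant times $(1+|b-c|)^{-\varepsilon}$ \cite{FS81}. Applying the theorem also with $b$ and $c$ exchanged gives the following.

\begin{cor}\label{c:weak}
Let $g>0$. Take $\varepsilon=0$ if $d\ge3$, and any $\varepsilon>0$ if $d=2$. For every sufficiently negative $\nu$ there is $C$ such that, for all $x\in\Z^d$,
\[
C^{-1}(1+|x|)^{-\varepsilon}\le\liminf_{\Lambda\uparrow\Z^d}\frac{\mathcal G_\Lambda(0,x)}{\mathcal G_\Lambda(0,0)}\le\limsup_{\Lambda\uparrow\Z^d}\frac{\mathcal G_\Lambda(0,x)}{\mathcal G_\Lambda(0,0)}\le C(1+|x|)^{\varepsilon}.
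\]
\end{cor}

Theorem~\ref{t:weak} rests on two lemmas. For $l\in[0,\infty)^\Lambda$ with support $S$, put
\begin{equation}\label{rho}
\rho_{ab}(l)=\sum_\omega\prod_{x\in S}\frac{l_x^{k_x-1}}{(k_x-1)!},
\end{equation}
where the sum is over all nearest-neighbour walks from $a$ to $b$ with range $S$, not necessarily self-avoiding, and $k_x$ is the number of visits to $x$. Let $U(t)=gt^2+(\nu+2d)t$. Integrating over the holding times gives
\begin{equation}\label{Gint}
\mathcal G_\Lambda(a,b)=\int\rho_{ab}(l)\prod_{x\in\Lambda}\e^{-U(l_x)}\big(\delta_0(\d l_x)+\d l_x\big),
\end{equation}
where $\delta_0$ is the unit mass at zero. Up to the factor $\e^{-2d\sum_xl_x}$, the function $\rho_{ab}$ is the joint density of the local times. It was expressed as an integral over angles in \cite{BHK07}, and we use the expansion in spanning trees of \cite{HKST18}, which we rederive in the form needed.

\begin{lemma}\label{l:harnack}
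Let $a,b,c\in S$, and put $J_{xy}=\sqrt{l_xl_y}$ for neighbours $x,y\in S$. Then
\[
\frac{\rho_{ac}(l)}{\sqrt{l_c}}\ge\langle\cos(\theta_b-\theta_c)\rangle_{2J}\,\frac{\rho_{ab}(l)}{\sqrt{l_b}} .
\]
\end{lemma}

\begin{proof}
We may assume that $b\ne c$. Let $n=(n_{xy})$ run over the families of non-negative integers indexed by the directed edges of $S$. Put $(\dv n)_x=\sum_y(n_{xy}-n_{yx})$ and $J^n=\prod J_{xy}^{n_{xy}}$. Let $t_o(n)$ be the number of spanning trees directed towards $o$ in the multigraph on $S$ with multiplicities $n$. For integer vectors $\mu$, expanding the exponential gives
\[
\Phi(\mu):=\int\cos(\mu\cdot\theta)\,\e^{2\sum_{\{x,y\}}J_{xy}\cos(\theta_x-\theta_y)}\prod_{x\in S}\frac{\d\theta_x}{2\pi}=\sum_{n\colon\dv n=\mu}\frac{J^n}{n!}.
\]
A spanning tree $\tau$ of $S$, when directed towards $o$, has divergence $2-\deg_\tau-2\one_o$. Removing its arcs from $n$ as in \eqref{treeexp}, we find that, for \emph{every} root $o\in S$,
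\begin{equation}\label{Psi}
\Psi(\mu):=\sum_\tau J^\tau\,\Phi(\deg_\tau-2+\mu)=\sum_{n\colon\dv n=\mu-2\one_o}t_o(n)\frac{J^n}{n!}.
\end{equation}
Let $\dv n=\one_a-\one_b$, and add an arc from $b$ to $a$. By the BEST theorem, $t_b(n)\prod_x(k_x-1)!/n!$ of the walks in \eqref{rho} have the jump numbers $n$. Since $J^n=(l_al_b)^{-1/2}\prod_xl_x^{k_x}$, it follows that
\begin{equation}\label{rhoPsi}
\rho_{ab}(l)=\frac{\sqrt{l_al_b}}{\prod_{x\in S}l_x}\,\Psi(\one_a+\one_b).
\end{equation}

With $\mu'=\one_b-\one_c$, Ginibre's inequality says that
\[
\Phi(\mu-\mu')+\Phi(\mu+\mu')\ge2\langle\cos(\theta_b-\theta_c)\rangle_{2J}\,\Phi(\mu).
\]
Summing over trees gives
\[
\Psi(\one_a+\one_c)+\Psi(\one_a+2\one_b-\one_c)\ge2\langle\cos(\theta_b-\theta_c)\rangle_{2J}\,\Psi(\one_a+\one_b).
\]
Use \eqref{Psi} with $o=c$ for the first term and $o=b$ for the second. Both become sums over $\dv n=\one_a-\one_c$, with the factors $t_c(n)$ and $t_b(n)$ respectively. Adding an arc from $c$ to $a$ shows, as in Lemma~\ref{l:count}(ii), that $t_b(n)\le t_c(n)$. So the second term is at most the first, and \eqref{rhoPsi} gives the claim.
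\end{proof}

The second lemma is a comparison of the type proved by Dario and Garban \cite{DG23}. We include a proof, which uses a differential inequality as in \cite{Pei26}.

\begin{lemma}\label{l:dilute}
Declare the sites of $\Lambda$ open independently with probability $p=(1+\e^{-8d\beta})^{-1}$. Give coupling $4\beta$ to the edges with two open ends and coupling zero to all others. Then the expected value of $\langle\cos(\theta_b-\theta_c)\rangle_J$ is at least $\langle\cos(\theta_b-\theta_c)\rangle_{\Lambda,\beta}$.
\end{lemma}

\begin{proof}
Consider couplings $\beta t_xt_y$ with $t\in[0,2]^\Lambda$. Let $f$ be the mean of $O=\cos(\theta_b-\theta_c)$ as a function of one variable $t_x$, and put $B=\beta\sum_{y\sim x}t_y\cos(\theta_x-\theta_y)$. Both $B$ and $B^2$ are non-negative combinations of functions $\cos(\mu\cdot\theta)$. By Ginibre's inequality, $f'=\operatorname{Cov}(O,B)\ge0$ and
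\[
f''=\operatorname{Cov}(O,B^2)-2\langle B\rangle f'\ge-8d\beta f'.
\]
Hence $f(2)-f(1)\ge\e^{-8d\beta}(f(1)-f(0))$, that is, $pf(2)+(1-p)f(0)\ge f(1)$. Starting from $t\equiv1$, apply this to one site after another.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Fix $\Lambda$ and $a$. Let $\mathbf P_b$ be the probability measure on $[0,\infty)^\Lambda$ obtained by normalizing the measure in \eqref{Gint}, let $\mathbf E_b$ be its expectation, and put $m=\max_b\mathbf E_b[l_b]<\infty$.

By \eqref{rho}, $\rho_{ab}(l)$ is non-decreasing in $l_x\in(0,\infty)$. If $x\in\{a,b\}$, it vanishes at $l_x=0$. If $x\notin S$ has a neighbour $y\in S$, we may insert an excursion to $x$ at any of the $k_y$ visits to $y$. This shows that the value of $\rho_{ab}$ for $l_x>0$ is at least $l_y$ times its value for $l_x=0$. Thus $\rho_{ab}$ is non-decreasing in $l_x\in[0,\infty)$ if $x=b$, or if $l_y\ge1$ for some $y\sim x$. In these cases
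\begin{equation}\label{cond}
\mathbf P_b\big(l_x<2\beta\mid(l_y)_{y\ne x}\big)\le\frac{1+\int_0^{2\beta}\e^{-U(t)}\,\d t}{\int_{2\beta}^\infty\e^{-U(t)}\,\d t}.
\end{equation}
The right side tends to zero as $\nu\to-\infty$. Choose $\nu_0$ so that it is at most $1-p$ for $\nu\le\nu_0$, with $p\ge\frac34$ as in Lemma~\ref{l:dilute}.

By \eqref{cond} and Markov's inequality, the event $\{2\beta\le l_b\le4m\}$ has $\mathbf P_b$-probability at least $\frac12$. Condition on it, and explore the connected component of $b$ in $\{x\colon l_x\ge2\beta\}$ one site at a time. Every site that is examined has a neighbour already known to be in the component, so \eqref{cond} applies. The component therefore dominates the open component of $b$ in site percolation with parameter $p$. On its edges we have $2\sqrt{l_xl_y}\ge4\beta$, and $l_c\ge1$ if it contains $c$. Lemma~\ref{l:harnack}, monotonicity in the couplings and Lemma~\ref{l:dilute} now give
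\begin{equation}\label{almost}
\frac{\mathcal G_\Lambda(a,c)}{\mathcal G_\Lambda(a,b)}\ge\mathbf E_b\Big[\sqrt{l_c/l_b}\;\langle\cos(\theta_b-\theta_c)\rangle_{2J}\Big]\ge\frac{\langle\cos(\theta_b-\theta_c)\rangle_{\Lambda,\beta}}{4\sqrt m}.
\end{equation}

It remains to bound $m$ independently of $\Lambda$ and $a$. Integrating out the last holding time by means of $\int_0^\infty U'(t+s)\e^{-U(t+s)}\,\d s=\e^{-U(t)}$, we get
\[
\mathcal G_\Lambda(a,b)\,\mathbf E_b[U'(l_b)]=\one\{a=b\}+\sum_{y\in\Lambda\colon y\sim b}\mathcal G_\Lambda(a,y).
\]
The XY correlation of two neighbours is at least its positive value for a single edge. So \eqref{almost} gives $\mathcal G_\Lambda(a,y)\le C\sqrt m\,\mathcal G_\Lambda(a,b)$ for $y\sim b$. Also $\mathcal G_\Lambda(a,a)\ge\int_0^\infty\e^{-U(t)}\,\d t$. For a site $b$ with $\mathbf E_b[l_b]=m$, we conclude that $2gm+\nu+2d\le C+C\sqrt m$. Hence $m\le C$.
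\end{proof}

\section{Discussion}\label{s:disc}

\subsection{Historical background}

Rigorous work on the dense phase in Euclidean boxes has concerned the length and the range of the walk. The transition to a length of the order of the volume was proved by Madras \cite{Mad95} for walks crossing a cube. Duminil-Copin, Kozma and Yadin \cite{DKY14} showed that the supercritical nearest-neighbour walk is space-filling. These results hold for all $z>z_c$, but they keep the endpoints fixed and do not compare different endpoints. More precise information is available in other geometries. The complete graph is treated in \cite{Sla20}, and Bauerschmidt and Slade \cite{BS20} computed the dense-phase two-point function of the continuous-time model on it. Golowich and Imbrie \cite{GI95} analysed the phase of broken supersymmetry on a hierarchical lattice by renormalization.

The closest result on a Euclidean lattice is due to Taggi \cite{Tag22}. He considered a self-avoiding walk on a torus in $d\ge3$, surrounded by fully packed loops with a positive integer number of colours, not too large, and proved the upper bound of Corollary~\ref{c:ham}(i) for its endpoint. Extensions to other loop models and step distributions are in \cite{QT23,KTW26}. These proofs use reflection positivity, and the surrounding loops are essential to them. Theorem~\ref{t:main} concerns the case without loops, and its bounds are pointwise and valid up to the boundary.

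Whether the two ends of a Hamiltonian path in a cube are correlated has been studied by simulation \cite{LBG04,Jac08}. The probability that they are adjacent is usually written as $N^{-\gamma d}$, so that independent ends correspond to $\gamma=1$. For the nearest-neighbour model in $d=3$ and $N\le64$, Jacobsen \cite{Jac08} estimated $\gamma=0.96\pm0.01$ and inferred a weak attraction between the ends. Corollary~\ref{c:ham} shows that $\gamma=1$ in the sufficiently spread-out model.

In two dimensions, Jacobsen, Read and Saleur \cite{JRS03} predicted that dense polymers with crossings form a massless Goldstone phase. Corollary~\ref{c:weak} confirms the absence of exponential decay at high density. Their prediction of true symmetry breaking in $d=2$ is stronger, and we do not prove it.

\subsection{Relation to other methods}

Paths with exponential intersection tails in $\Z^3$ were constructed by Benjamini, Pemantle and Peres \cite{BPP98}. Averaging over such paths was used to prove long-range order in group synchronization \cite{AMMSS18} and in spin systems on the Nishimori line \cite{GS22}. There the second moment is controlled by the independence of the disorder. Here it is itself a partition function, and the estimate closes because Lemma~\ref{l:count}(iii) bounds it by the largest of the quantities $Z_y$ being compared. The reversals in Step 6 are the rotations of P\'osa \cite{Pos76}. Multivalued maps such as \eqref{mvm} are standard for self-avoiding walks, and filling empty regions with long excursions, as in Lemma~\ref{l:local}, is also the mechanism of \cite{DKY14}.

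The spread-out structure enters our argument through the fact that neighbouring cells are completely joined. This makes the counting in Lemma~\ref{l:count} exact. An error at each cell would accumulate along the path $\gamma$, so an extension to the strictly self-avoiding nearest-neighbour walk would need a substitute for that lemma.

\end{document}
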